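\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Well-posed and ill-posed problems of $p$-Laplace type\\
with data beyond the dual of the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}
For every operator of $p$-Laplace type with $p\ne2$, and in every domain of finite measure,
we construct Neumann and Dirichlet problems with a continuum of solutions whose gradients lie
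in $L^r$ for all $r<p$. This answers in the negative the uniqueness question in the
Iwaniec--Sbordone theory of very weak solutions. We also find the exact limit of uniqueness
on two scales. For logarithmic weights $\omega$, it holds in the class
$|\nabla u|^p\omega(|\nabla u|)\in L^1$ on a Lipschitz domain if and only if
$\int^\infty\omega(t)^{|1/2-1/p|}\,dt/t=\infty$. For approximable solutions with compactly
supported data in $W^{-s,q}$, it holds if and only if $s\le\alpha+(1-\alpha)p/q'$, where
$\alpha=(p-n)_+/(p-1)$. When $p>n$, this yields well-posedness in a range of data larger than
the one given by duality.

\begin{center}{\bf R\'esum\'e}\end{center}
Pour les \'equations du type $p$-laplacien, $p\neq2$, nous montrons que l'unicit\'e est en
d\'efaut dans $W^{1,r}$ pour tout $r<p$. Nous d\'eterminons le seuil exact d'unicit\'e dans
les classes d'Orlicz logarithmiques, ainsi que pour les donn\'ees dans les espaces de Sobolev
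d'ordre n\'egatif.

\section{Introduction and main results}\label{sec1}

We ask how irregular the datum $f$ may be if the Neumann or Dirichlet problem
\begin{equation}\label{P}
\begin{cases}
-\dv(a(x,\nabla u))=f&\text{in }\Omega\\
a(x,\nabla u)\cdot{\bf n}=0\quad(\text{or }u=0)&\text{on }\partial\Omega
\end{cases}
\end{equation}
is to remain well posed. Throughout the paper:

$\Omega\subset\rn$, $n\ge2$, is open and connected, and $|\Omega|<\infty$;

$1<p<\infty$, $p\ne2$, and a prime denotes the H\"older conjugate of an exponent;

$a$ is a Carath\'eodory function with $a(x,0)=0$, and for some $L\ge1$
\begin{align}
[a(x,\xi)-a(x,\eta)]\cdot(\xi-\eta)&\ge L^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\label{a1}\\
|a(x,\xi)-a(x,\eta)|&\le L(|\xi|+|\eta|)^{p-2}|\xi-\eta|.\label{a2}
\end{align}
The model is $a(x,\xi)=|\xi|^{p-2}\xi$. All statements refer to either boundary condition,
and uniqueness for the Neumann problem is meant up to additive constants.

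Two theories of well-posedness are classical. That of Browder and Minty applies when $f$ is
in the dual of the energy space. The other one applies when $f\in L^1$
\cite{BBGGPV,DallA}, and extends to sums of data of the two kinds \cite{BGO}. It selects the
\emph{approximable} solution, the limit of the solutions with regularized data. Alvino,
Cianchi, Maz'ya and Mercaldo \cite{ACMM}, whose paper is our starting point, developed it for
Neumann problems in irregular domains.

A third theory, due to Iwaniec and Sbordone \cite{IS}, concerns $f=-\dv F$ with
$F\in L^{r/(p-1)}$ and $r$ slightly less than $p$. In regular domains there are then
solutions with $\nabla u\in L^r$, they obey the natural a priori estimate, and they have
finite energy if $F\in L^{p'}$; see \cite{IS,Le,BuS}. For $p=2$ they are unique, by Meyers'
estimate \cite{Me}. For $p\neq2$ uniqueness was left open and, to our knowledge, has remained
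so. Greco, Iwaniec and Sbordone \cite{GIS} proved it in the grand Sobolev space, and Farroni,
Greco and Moscariello \cite{FGM} for $\nabla u\in L^p\log^{-\theta}L$ with
$\theta\le p/|p-2|$. The pathological solutions of Serrin \cite{Se} and of Colombo and Tione
\cite{CT} do not bear on the question. They solve homogeneous equations, and hence their
integrability exponent stays away from $p$ for a given operator.

We show that uniqueness fails for every $r<p$, and we find where it stops. Let
$\omega:[0,\infty)\to(0,\infty)$ be a non-increasing function such that, for some $c>0$,
\begin{equation}\label{om}
\lim_{t\to\infty}\omega(t)=0\qquad\text{and}\qquad\omega(t^2)\ge c\,\omega(t)\quad\text{for }t\ge1.
\end{equation}
Set
\[
\Phi(t)=t^p\omega(t),\qquad \D(F)=\int_\Omega\Phi\big(|F|^{\frac1{p-1}}\big)\,dx,\qquad
\gamma=\Big|\frac12-\frac1p\Big|.
\]
If $\Phi(|\nabla u|)\in L^1(\Omega)$, then $\nabla u\in L^r(\Omega)$ for every $r<p$.
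Solutions are understood in the sense of distributions, as specified in Section \ref{s21}.

\begin{theorem}\label{t1}
Assume that
\begin{equation}\label{conv}
\int_1^\infty\omega(t)^\gamma\,\frac{dt}t<\infty.
\end{equation}
Then, for every $\Omega$ and $a$, there is a field $F$ with compact support in $\Omega$ and
$\D(F)<\infty$ such that problem \eqref{P} with $f=-\dv F$ has solutions $u^t$, $t\in\R$, with
pairwise distinct gradients and with $\Phi(|\nabla u^t|)\in L^1(\Omega)$.
Each $u^t$ is the a.e.\ limit of finite energy solutions with data $-\dv\widetilde F_k$, where
$\D(\widetilde F_k-F)\to0$.
\end{theorem}

Condition \eqref{conv} is exact.

\begin{theorem}\label{t2}
Let $\Omega$ be a bounded Lipschitz domain or, for the Neumann problem, any bounded uniform
domain. Assume that
\begin{equation}\label{div}
\int_1^\infty\omega(t)^\gamma\,\frac{dt}t=\infty.
\end{equation}
If $\D(F)<\infty$, then problem \eqref{P} with $f=-\dv F$ has a unique solution $u$ such that
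$\Phi(|\nabla u|)\in L^1(\Omega)$. If $v$ is the solution associated with $\widetilde F$, then
for every $\ep>0$
\begin{equation}\label{cd}
\int_\Omega\Phi(|\nabla u-\nabla v|)\,dx\le\ep\big(1+\D(F)+\D(\widetilde F)\big)
+C_\ep\,\D(F-\widetilde F),
\end{equation}
where $C_\ep$ is independent of $F$ and $\widetilde F$.
\end{theorem}

In particular, uniqueness holds in $L^p\log^{-\theta}L$ if and only if $\theta\le2p/|p-2|$.
This is twice the exponent of \cite{FGM}.

We next consider the spaces $W^{-s,q}$, which connect the data of \cite{IS} with those of
\cite{ACMM}. Let $0<s\le1$ and $1<q<\infty$. The relevant balance between the smoothness and
the integrability of the datum turns out to be
\begin{equation}\label{bal}
s\le\alpha+(1-\alpha)\frac p{q'},\qquad\text{where}\quad\alpha=\frac{(p-n)_+}{p-1}.
\end{equation}

\begin{theorem}\label{t3}
{\rm(i)} If \eqref{bal} holds, then for every $f\in W^{-s,q}$ with compact support in $\Omega$
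problem \eqref{P} has at most one solution approximable in $W^{-s,q}$.

\noindent{\rm(ii)} Let $a$ be independent of $x$. There exist a distribution $f$ with compact
support in $\Omega$, and solutions $u^t$, $t\in\R$, to \eqref{P} with pairwise distinct
gradients, with the following property. Whenever \eqref{bal} fails, $f\in W^{-s,q}$ and every
$u^t$ is approximable in $W^{-s,q}$.
\end{theorem}

When $p\le n$, data satisfying \eqref{bal} belong to $L^1+W^{-1,p'}$, and part (i) is
essentially known \cite{BGO}. Part (ii) then shows that, on this scale, nothing can be added
to the two classical theories. When $p>n$ the outcome is different. If $q<p'$, duality only
covers $s\le1-\frac np(1-\frac p{q'})$, whereas \eqref{bal} is the weaker condition
$s\le1-\frac{n-1}{p-1}(1-\frac p{q'})$. The problem is well posed in the whole of this larger
range, with no regularity of $\Omega$.

\begin{theorem}\label{t4}
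Let $p>n$ and $1<q<p'$, and assume \eqref{bal}. Let $E\subset\Omega$ be compact. For every
$f\in W^{-s,q}$ supported in $E$, problem \eqref{P} has a unique solution $u$ approximable in
$W^{-s,q}$. If $v$ corresponds to another such datum $g$, then
\begin{equation}\label{sup}
\osc_\Omega(u-v)\le C\|f-g\|_{W^{-s,q}}^{\frac1{p-1}},
\end{equation}
with $C$ independent of $f$ and $g$. Moreover, the map $f\mapsto\nabla u$ takes values in
$L^{q(p-1)}(\Omega)$ and is H\"older continuous on bounded sets.
\end{theorem}

Let us describe the proofs and their sources. The difference of two solutions solves an
equation with conductivity $(|\nabla u|+|\nabla v|)^{p-2}$. Since the datum is at our
disposal, so is one of the solutions, and for $p\neq2$ we can use it to shape this
conductivity. We do so in such a way that a Lavrentiev phenomenon occurs. The device that
detects the phenomenon, a function and a divergence-free field living on complementary cones,
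goes back to Zhikov \cite{Zh}. Lemma \ref{pair} is a variant of its fractal version, due to
Balci, Diening and Surnachev \cite{BDS}; see \cite{BaS} for logarithmic examples.
Theorem \ref{t2} uses Lipschitz truncation \cite{AF}, integrated over the levels as in
\cite{Le,BuS}. The new point is the choice of the weight in this integration.
Theorem \ref{t4} rests on Maz'ya's reparametrization of a function by the flux through its
level sets \cite[Section 2.2]{Ma}, which enters the estimates of \cite{ACMM} through
capacities. Here we use the reparametrized difference of two solutions as a test function.

Section \ref{sec2} contains definitions and tools. Theorems \ref{t1} and \ref{t2} are proved
in Sections \ref{sec3} and \ref{sec4}, and Theorems \ref{t3} and \ref{t4} in Section
\ref{sec5}. Special cases are discussed in Section \ref{sec6}.

\section{Background and preliminaries}\label{sec2}

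We write $a(\xi)$ for $a(x,\xi)$. Integrals with no domain indicated are taken over $\Omega$
with respect to Lebesgue measure. By $M$ we denote the Hardy--Littlewood maximal operator,
functions on $\Omega$ being extended by $0$.

\subsection{Solutions}\label{s21}

For the Neumann problem let $\V^r=\{u\in W^{1,1}_{\rm loc}(\Omega):\nabla u\in L^r(\Omega)\}$
and $\T=W^{1,\infty}(\Omega)$. For the Dirichlet problem let $\V^r=W^{1,r}_0(\Omega)$, and let
$\T$ consist of the Lipschitz functions on $\rn$ that vanish outside $\Omega$. A
\emph{solution} to \eqref{P} is a function $u\in\V^1$ such that
$|\nabla u|^{p-1}\in L^1(\Omega)$ and
\begin{equation}\label{sol}
\int a(\nabla u)\cdot\nabla\phi=\langle f,\phi\rangle\qquad\text{for every }\phi\in\T.
\end{equation}
If $f=-\dv F$ with $F\in L^1$, the right-hand side means $\int F\cdot\nabla\phi$, so that the
Neumann condition formally reads $(a(\nabla u)-F)\cdot{\bf n}=0$.

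The space $W^{-s,q}$ is the dual of the Sobolev--Slobodeckij space $W^{s,q'}(\rn)$. If
$f\in W^{-s,q}$ has compact support in $\Omega$, then $\langle f,\phi\rangle$ means
$\langle f,\chi\phi\rangle$, where $\chi\in C_c^\infty(\Omega)$ equals $1$ near the support.
For the Neumann problem such data are always assumed to satisfy $\langle f,1\rangle=0$.

If $F\in L^{p'}$, or if $f\in W^{-1,p'}$ has compact support in $\Omega$, the Browder--Minty
theorem gives a unique $u\in\V^p$ satisfying \eqref{sol} for all $\phi\in\V^p$. We call it the
\emph{weak solution}. Following \cite{ACMM}, we call a solution $u$ \emph{approximable in
$W^{-s,q}$} if there are $f_k\in W^{-s,q}\cap W^{-1,p'}$, supported in a fixed compact subset
of $\Omega$, and corresponding weak solutions $u_k$, such that $f_k\to f$ in $W^{-s,q}$ and
$u_k\to u$ a.e.

\subsection{Spaces of Sobolev type}

If $\Omega$ is $\rn$ or a bounded uniform domain, and $z\in W^{1,1}_{\rm loc}(\Omega)$ has an
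integrable gradient, then, outside a null set,
\begin{equation}\label{haj}
|z(x)-z(y)|\le C|x-y|\big(M\nabla z(x)+M\nabla z(y)\big);
\end{equation}
see \cite{HK,BjS}. If $\Omega$ is a bounded Lipschitz domain and $z\in W^{1,1}_0(\Omega)$, one
also has $|z|\le C\dist(\cdot,\partial\Omega)M\nabla z$. McShane's extension then gives the
Lipschitz truncation \cite{AF,DMS}. Namely, if $\Omega$ is as in Theorem \ref{t2}, $z\in\V^1$
and $\lambda>0$, there exists $z_\lambda\in\T$ such that
\begin{equation}\label{trunc}
|\nabla z_\lambda|\le C\lambda,\qquad
\nabla z_\lambda=\nabla z\ \text{ a.e.\ in }\{M\nabla z\le\lambda\},\qquad C=C(\Omega).
\end{equation}

We shall use the standard inequalities \cite{Tr}
\begin{equation}\label{neg}
\|\dv P\|_{W^{-s,q}}\le C\|P\|_{W^{1-s,q}(\rn)},\qquad
\|h\|_{W^{-s,q}}\le C\|h\|_{L^q}^{1-s}\|h\|_{W^{-1,q}}^s,
\end{equation}
and the following Gagliardo--Nirenberg inequality, where $C^{0,0}$ stands for $L^\infty$.

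\begin{lemma}\label{GN}
Assume \eqref{bal}, and let $\vartheta=\min\{1,p/q'\}$. For $\phi$ supported in a fixed
compact set,
\[
\|\phi\|_{W^{s,q'}(\rn)}\le C\|\phi\|_{C^{0,\alpha}}^{1-\vartheta}\|\phi\|_{W^{1,p}}^{\vartheta}.
\]
\end{lemma}
\begin{proof}
This is clear if $q'\le p$. Otherwise we may assume equality in \eqref{bal}, so that
$\alpha<s<1$. Let $N=\|\phi\|_{C^{0,\alpha}}$. By \eqref{haj} and symmetry, the Gagliardo
seminorm satisfies
\[
[\phi]_{s,q'}^{q'}\le C\int_\rn\int_0^\infty\min\{N\rho^\alpha,\rho M\nabla\phi(x)\}^{q'}
\frac{d\rho}{\rho^{1+sq'}}\,dx=CN^{q'-p}\int_\rn(M\nabla\phi)^p\,dx.
\]
Conclude by the maximal theorem and by $\int|\phi|^{q'}\le N^{q'-p}\int|\phi|^p$.
\end{proof}

\subsection{Weights}\label{s23}

Let $\ep_*=\frac12\min\{1,p-1\}$. We call a locally Lipschitz function
$\varrho:[0,\infty)\to(0,1]$ \emph{slow} if $0\le-t\varrho'(t)\le\ep_*\varrho(t)$ a.e. In this
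case $t^{\ep_*}\varrho(t)$ is non-decreasing. Weighted geometric means of slow functions are
slow.

Our statements do not change if $\omega$ is replaced by a comparable function. By \eqref{om},
the function $\widetilde\omega(t)=\int_1^2\omega(t^\sigma)\,d\sigma$ is comparable with
$\omega$ for $t>1$, and $0\le-t\widetilde\omega'(t)\le C\widetilde\omega(t)/\log t$. On making
it constant on a long initial interval and normalizing, we may and do assume that
\begin{equation}\label{om2}
\omega\text{ is slow},\qquad\omega(0)=1,\qquad t\omega'(t)/\omega(t)\to0\ \text{ as }t\to\infty.
\end{equation}
Iteration of \eqref{om} gives $\omega(t)\ge c(\log t)^{-N}$ for $t\ge2$ and some $N$.

If $\varrho$ is slow, $h,g\ge0$ and $0<\eta<1$, then
\begin{equation}\label{split}
h^p\varrho(h)\le\eta\,g^p\varrho(g)+\eta^{-1}h^p\varrho(g),
\end{equation}
as one sees by distinguishing the cases $h\le\eta g$ and $h>\eta g$.

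\begin{lemma}\label{max}
Let $\varrho$ be slow, let $h,\kappa\ge0$ satisfy $h^p\varrho(h),\kappa^p\in L^1(\Omega)$, and
set $g=Mh+\kappa$. Then $g^p\varrho(g)\in L^1(\Omega)$ and, with $C=C(n,p)$,
\[
\int g^p\varrho(g)\le C\int\big(h^p\varrho(h)+\kappa^p\big),\qquad
\int g^p\varrho(g)\le C\int\big(h^p\varrho(g)+\kappa^p\big).
\]
\end{lemma}
\begin{proof}
Let $\Psi(t)=t^p\varrho(t)$. Then $\Psi(2t)\le2^p\Psi(t)$, and $\Psi(t)/t^{p-\ep_*}$ is
non-decreasing, with $p-\ep_*>1$. Thus $\int_0^{2h}\Psi'(t)\,dt/t\le C\Psi(h)/h$. The first
inequality follows on integrating $|\{Mh>t\}|\le Ct^{-1}\int_{\{h>t/2\}}h$ against
$\Psi'(t)\,dt$. The second follows from the first and from \eqref{split} with a small $\eta$.
\end{proof}

\subsection{Pointwise inequalities}

Let $X=a(\xi)-a(\eta)$, $e=X\cdot(\xi-\eta)$ and $G=|\xi|+|\eta|$. By \eqref{a1} and
\eqref{a2},
\begin{align}
&|\xi-\eta|^p\le Ce,&&|X|\le Ce^{1/2}G^{p\gamma}&&\text{if }p>2,\label{e1}\\
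&|\xi-\eta|^p\le Ce^{p/2}G^{p(1-p/2)},&&|X|^{p'}\le Ce&&\text{if }p<2.\label{e2}
\end{align}
For $\sigma,\tau\ge0$ define the shifted functions (cf.\ \cite{DE})
\[
A(\sigma,\tau)=(\sigma+\tau)^{p-2}\tau^2,\qquad A^*(\sigma,\tau)=(\sigma^{p-1}+\tau)^{p'-2}\tau^2,
\]
and let $B(\sigma,\tau)=A(\sigma,\tau)/\tau$. Then $e\ge cA(|\eta|,|\xi-\eta|)$ and
$|X|\le CB(|\eta|,|\xi-\eta|)$. The function $B(\sigma,\cdot)$ is increasing and doubling, and
its inverse is comparable with $A^*(\sigma,\tau)/\tau$. Hence, for every $\delta>0$,
\begin{equation}\label{young}
\tau\tau_1\le\delta A(\sigma,\tau)+C_\delta A^*(\sigma,\tau_1),\qquad
B(\sigma,\tau)\tau_1\le\delta A(\sigma,\tau)+C_\delta A(\sigma,\tau_1).
\end{equation}
Note also that $\tau\le\sigma+CA(\sigma,\tau)^{1/p}$.

\section{Ill-posed problems}\label{sec3}

In this section we assume \eqref{conv}. After a translation and a dilation, we may suppose
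that $[-6,6]^n\subset\Omega$. Distances are measured in the maximum norm.

\subsection{A singular set and two fields}\label{s31}

Let $\ell_k=2^{-k}$ and $\ep_k=\omega(2^k)^\gamma$. Then $\ep_k$ is non-increasing, and
\begin{equation}\label{eps}
\textstyle\sum_k\ep_k<\infty,\qquad\ep_{k+1}/\ep_k\to1,\qquad ck^{-N}\le\ep_k\le1
\end{equation}
for some $N$. Set $\zeta_k=2^k$ if $p<n$, and $\beta_k=2^{(n-1)k}$ if $p\ge n$. Define the
other one of these two sequences, and a third sequence $G_k$, by
\begin{align*}
&\zeta_k^{p-1}=\ep_k\beta_k,&&G_k=\zeta_k\,\ep_k^{-2/(p-2)}&&\text{if }p>2,\\
&\beta_k=(\ep_k\zeta_k)^{p-1},&&G_k=\zeta_k\,\ep_k^{-p/(2-p)}&&\text{if }p<2.
\end{align*}
With $V_k=1/(\zeta_k\beta_k)$, direct computation gives
\begin{equation}\label{id}
\begin{cases}
V_k\zeta_k^p=V_k\beta_k^2G_k^{2-p}=\ep_k&\text{if }p>2,\\
V_k\beta_k^{p'}=V_k\zeta_k^2G_k^{p-2}=\ep_k&\text{if }p<2,
\end{cases}
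\qquad V_kG_k^p=\ep_k^{1-1/\gamma}.
\end{equation}
The sequences $\zeta_k$ and $\beta_k$ grow geometrically, and $\zeta_k\le G_k$,
$\beta_k\le G_k^{p-1}$. Thus $\omega(G_k)\le C\omega(2^k)$ by \eqref{om}, and
\begin{equation}\label{mod}
V_k\Phi(G_k)\le C\ep_k.
\end{equation}

Given $I\subset\mathbb N$, let $\mu_I$ be the law of $\sum_{j\in I}\sigma_j2^{-j}$, where the
$\sigma_j$ are independent and uniform on $\{0,1\}$, and let $K_I\subset[0,1]$ be its support.
Set $N(k)=\#(I\cap[1,k])$. Then $K_I$ is covered by $2^{N(k)}$ intervals of length $\ell_k$,
and any interval of this length has $\mu_I$-measure at most $3\cdot2^{-N(k)}$. If a positive
sequence $\lambda_k$ satisfies $1\le\lambda_{k+1}/\lambda_k\le2$ for large $k$, one can choose
$I$ so that $N(k)=k-\log_2\lambda_k+O(1)$. For this choice,
\begin{equation}\label{cant}
|\{\dist(\cdot,K_I)\le22\ell_k\}|\le C/\lambda_k,\qquad
\mu_I(J)\le C\lambda_k\ell_k\ \text{ for intervals with }|J|\le22\ell_k.
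\end{equation}
By \eqref{eps}, this applies to $\lambda_k=\zeta_k$ and to $\lambda_k=\beta_k^{1/(n-1)}$. Call
the resulting sets and measures $K_1,\mu_1$ and $K_2,\mu_2$. If $p<n$, we take $K_1=\{0\}$.
Writing $x=(x_1,x')$, define
\[
K=K_1\times K_2^{n-1},\quad d_1(x)=\dist(x_1,K_1),\quad d_2(x)=\dist(x',K_2^{n-1}),\quad
d=\max\{d_1,d_2\},
\]
\[
D_1=\{d_1\le d_2/4\},\qquad D_2=\{d_2\le d_1/4\},\qquad N_k=\{d_1\le\ell_k/4,\ d_2\le\ell_k\}.
\]
The sets $K_1$ and $K_2$ are Lebesgue null, and $D_1\cap D_2=\bigcap_kN_k=K$.

Consider the maximal closed dyadic cubes $Q$ on which $d\ge10\,\ell(Q)$, where $\ell(Q)$ is
the side length. These Whitney cubes tile $\rn\setminus K$, and $d<22\,\ell(Q)$ on $Q$. None
of them meets both $D_1$ and $D_2$. Indeed, $d_2-d_1\ge7\ell(Q)$ on $Q\cap D_1$ and
$d_2-d_1<0$ on $Q\cap D_2$, whereas $d_2-d_1$ oscillates by at most $2\ell(Q)$ on $Q$. For
$j\ge5$, let $U_j$ be the union of the Whitney cubes of side $\ell_j$. Then
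$U_j\subset\{d<1\}$ and, by \eqref{cant},
\begin{equation}\label{vol}
|U_j|+|N_j|\le CV_j.
\end{equation}

\begin{lemma}\label{pair}
There exist a bounded function $\psi\in W^{1,1}(\rn)$, Lipschitz functions $\psi_k$, $k\ge5$,
and a field $b\in L^1(\rn)$, all supported in $(-6,6)^n$, such that:

\noindent{\rm(i)} $\nabla\psi$ and $b$ are bounded outside each neighbourhood of $K$, and
$|\nabla\psi|\le C\zeta_j$, $|b|\le C\beta_j$ in $U_j$;

\noindent{\rm(ii)} a.e.\ in $\{d<1\}$, $\nabla\psi=0$ outside $D_1$ and $b=0$ outside $D_2$;

\noindent{\rm(iii)} $\psi_k=\psi$ outside $N_k$, and $|\nabla\psi_k|\le C\zeta_k$ in $N_k$;
if $p<n$, then $\nabla\psi_k$ is constant in $N_k$;

\noindent{\rm(iv)} $\dv b=0$ in $\rn$, and $\int b\cdot\nabla\psi=-1$.
\end{lemma}

\begin{proof}
Let $S(\tau)=\max\{0,\min\{1,2\tau+\frac12\}\}$, and let $\eta\in C_c^\infty((-6,6)^n)$ equal
$1$ on $[-5,5]^n$. Define
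\[
\psi_k(x)=\eta(x)\int_\R S\Big(\frac{x_1-y}{\rho_k(x)}\Big)\,d\mu_1(y),\qquad
\rho_k=\max\{d_2,\ell_k\}.
\]
Where $d_1>\rho_k/4$, the integral equals $\mu_1((-\infty,x_1))$ and is locally constant.
Everywhere, its gradient is bounded by $C\mu_1([x_1-\rho_k/2,x_1+\rho_k/2])/\rho_k$. Outside
$N_k$ we have $\psi_l=\psi_k$ for all $l\ge k$, and we call $\psi$ this common value. The
assertions on $\psi$ and $\psi_k$ in (i)--(iii) follow from \eqref{cant}. Since
$\sum_jV_j\zeta_j=\sum_j1/\beta_j<\infty$, the sequence $\psi_k$ converges to $\psi$ in
$W^{1,1}$.

Let $y$ have law $\mu_2^{\otimes(n-1)}$, and let $\tau$ be independent of $y$ and uniform on
$[-\frac14,\frac14]^{n-1}$. Consider the random Lipschitz arc
\[
x_1\mapsto\big(x_1,\,y+\tau\dist(x_1,K_1)\big),\qquad-1\le x_1\le x_+:=1+\max K_1.
\]
It lies in $D_2$ and joins $(-1,y+\tau)$ to $(x_+,y+\tau)$. We close it by a return path
parallel to the $(x_1,x_2)$-plane. This consists of a half circle in $\{x_1\ge x_+\}$ centred
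at $(x_1,x_2)=(x_+,2)$, a segment parallel to the $x_1$-axis, and a half circle in
$\{x_1\le-1\}$ centred at $(-1,2)$. The return path lies in $[-5,5]^n\cap\{d\ge1\}$.

Define a vector measure $b$ by letting $\int\Xi\cdot db$ be the expected line integral of the
continuous field $\Xi$ along the closed curve. Then $\dv b=0$. Since $|K_1|=0$, the
contribution of the arc is absolutely continuous. It is supported in $D_2$, and its density at
$x$ is bounded by
\[
C\,d_1(x)^{1-n}\,\mu_2^{\otimes(n-1)}\big(\{y:|y-x'|\le d_1(x)/4\}\big).
\]
By \eqref{cant}, this is at most $C\beta_j$ in $U_j\cap D_2$. The contribution of the return
path has a bounded density, because $y+\tau$ has one and the radii of the half circles lie in
$[\frac34,\frac94]$. This proves (i) and (ii) for $b$.

The arc contributes nothing to $\int b\cdot\nabla\psi$, since $D_1\cap D_2$ is null. Near the
return paths $\psi$ is Lipschitz, and along each of them it goes from $1$ to $0$. Hence (iv)
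holds.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}\label{s32}

{\bf Step 1.} \emph{The datum.} Let $D=D_2$ if $p>2$, and $D=D_1$ if $p<2$. For $j\ge5$, on
each Whitney cube $Q$ of side $\ell_j$ that meets $D$, set
\[
w(x)=G_j\dist(x,\rn\setminus Q),
\]
and set $w=0$ elsewhere. Let $w_k=w\sum_{j\le k+4}\one_{U_j}$ for $k\ge5$. Then $w_k$ is
Lipschitz, and $w_k=w$ in $\{d\ge\ell_k\}$. Moreover, $|\nabla w|=G_j$ a.e.\ in $U_j\cap D$.
By \eqref{mod} and \eqref{vol}, $w\in W^{1,1}(\rn)$ and $\Phi(|\nabla w|)\in L^1$. We take
\[
F=a(\nabla w),
\]
so that $\D(F)<\infty$. By Lemma \ref{pair}(ii),
\begin{equation}\label{disj}
\nabla w=0\ \text{ a.e.\ in }\{\nabla\psi\ne0\}\ \text{ if }p>2,\qquad
\nabla w=0\ \text{ a.e.\ in }\{b\ne0\}\ \text{ if }p<2.
\end{equation}
Recall that $A^*(\sigma,\tau)\le\sigma^{2-p}\tau^2$ if $p>2$, and
$A(\sigma,\tau)\le\sigma^{p-2}\tau^2$ if $p<2$. Thus \eqref{id} and \eqref{vol} show that
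$A(|\nabla w|,|\nabla\psi|)+A^*(|\nabla w|,|b|)$ has integral at most $C\ep_j$ over $U_j$.
Therefore
\begin{equation}\label{fin}
\int A(|\nabla w|,|\nabla\psi|)+\int A^*(|\nabla w|,|b|)<\infty.
\end{equation}
In particular, $\nabla\psi\in L^p$ if $p>2$, and $b\in L^{p'}$ if $p<2$.

\smallskip\noindent
{\bf Step 2.} \emph{Approximating problems.} Fix $t\in\R$; constants may depend on $t$. Let
$\chi_k=\min\{1,(2-d/\ell_k)_+\}$, and define the bounded fields
\begin{equation}\label{Fk}
\begin{aligned}
&\xi_k=\nabla w_k,&&F_k=a(\xi_k)+t(1-\chi_k)b&&\text{if }p>2,\\
&\xi_k=\nabla w_k+t\one_{N_k}\nabla\psi_k,\quad&&F_k=a(\xi_k)&&\text{if }p<2.
\end{aligned}
\end{equation}
Set $\widetilde F_k=F_k-tb$ if $p>2$, and $\widetilde F_k=F_k$ if $p<2$. Then
$\dv\widetilde F_k=\dv F_k$. The field $\widetilde F_k-F$ is supported in $\{d\le2\ell_k\}$,
and $|\widetilde F_k-F|^{1/(p-1)}\le C(G_j+G_k\one_{N_k})$ in $U_j$. By \eqref{mod} and
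\eqref{vol},
\begin{equation}\label{data}
\D(\widetilde F_k-F)\le C\sum_{j\ge k}\ep_j\to0,\qquad\int\Phi(|\xi_k|)\le C.
\end{equation}
Let $u_k$ be the weak solution with datum $-\dv F_k$, normalized in the Neumann case to have
mean zero on $[0,1]^n$. Write $E_k=\nabla u_k-\xi_k$ and $X_k=a(\nabla u_k)-a(\xi_k)$.

If $p>2$, the test function $u_k-w_k$ gives
\[
\int X_k\cdot E_k=t\int(1-\chi_k)\,b\cdot E_k.
\]
If $p<2$, the function $u_k-w_k-t\psi_k$ has gradient
$E_k-t\one_{\Omega\setminus N_k}\nabla\psi$, and using it as a test function gives
\[
\int X_k\cdot E_k=t\int_{\Omega\setminus N_k}X_k\cdot\nabla\psi.
\]
In both cases the integrand on the right vanishes in $\{d\le\ell_k\}$, and outside this set
$\xi_k=\nabla w$. Hence \eqref{young} and \eqref{fin} yield
\begin{equation}\label{en}
\int A(|\xi_k|,|E_k|)\le C.
\end{equation}

\smallskip\noindent
{\bf Step 3.} \emph{Passage to the limit.} We have
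$|\nabla u_k|\le2|\xi_k|+CA(|\xi_k|,|E_k|)^{1/p}$. By \eqref{data} and \eqref{en},
$\int\Phi(|\nabla u_k|)\le C$, and $u_k$ is bounded in $W^{1,p}_{\rm loc}(\Omega\setminus K)$.
Along a subsequence, $u_k$ converges to some $u^t$ in $L^1_{\rm loc}(\Omega)$, in
$L^p_{\rm loc}(\Omega\setminus K)$ and a.e.

Let $0\le\eta\in C_c^\infty(\Omega\setminus K)$. For large $k$ and $l$, $F_k=F_l$ on the
support of $\eta$. Testing with $\eta(u_k-u_l)$ shows that
\[
\int\eta\,[a(\nabla u_k)-a(\nabla u_l)]\cdot(\nabla u_k-\nabla u_l)\to0.
\]
By \eqref{e1} and \eqref{e2}, $\nabla u_k$ converges in $L^p_{\rm loc}(\Omega\setminus K)$,
and hence a.e.\ along a further subsequence. By Vitali's theorem it converges in $L^r(\Omega)$
for every $r<p$. Thus $u^t\in\V^1$ and $a(\nabla u_k)\to a(\nabla u^t)$ in $L^1(\Omega)$.
Since $\widetilde F_k\to F$ in $L^1$, the function $u^t$ solves \eqref{P} with $f=-\dv F$. By
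Fatou's lemma, $\Phi(|\nabla u^t|)\in L^1(\Omega)$.

\smallskip\noindent
{\bf Step 4.} \emph{The gradient of $u^t$ determines $t$.} Let $p>2$. Then $\psi\in\V^p$, and
$\xi_k=0$ in $\{\nabla\psi\ne0\}$ by \eqref{disj}. Since $b\cdot\nabla\psi=0$ in $\{d<1\}$,
testing with $\psi$ gives $\int a(\nabla u_k)\cdot\nabla\psi=-t$. By \eqref{en},
$a(\nabla u_k)$ is bounded in $L^{p'}(\{\nabla\psi\neq0\})$, so it converges weakly there to
its a.e.\ limit. Hence
\[
\int a(\nabla u^t)\cdot\nabla\psi=-t.
\]

Let $p<2$. The field $b\in L^{p'}$ is divergence free and has compact support in $\Omega$.
Hence it is orthogonal to $\nabla(u_k-w_k-t\psi_k)$, that is, $\int b\cdot E_k=-t$. In
$N_k\cap\{b\ne0\}$ we have $|\xi_k|\le C\zeta_k$, by \eqref{disj}. Also, the sequence
$V_j\beta_j^2=\beta_j/\zeta_j$ decreases geometrically for large $j$. Therefore
\[
\int_{N_k}A^*(|\xi_k|,|b|)\le C\int_{N_k}|b|^{p'}+C\zeta_k^{2-p}\sum_{j\ge k}V_j\beta_j^2
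\le C\int_{N_k}|b|^{p'}+C\ep_k^{p-1}\to0.
\]
By \eqref{young} and \eqref{en}, $\int_{N_k}|b||E_k|\to0$. In $\{b\ne0\}\setminus N_k$ we have
$\xi_k=0$. So $E_k\one_{\{b\neq0\}\setminus N_k}$ is bounded in $L^p$, and it converges a.e.\
to $\nabla u^t\one_{\{b\ne0\}}$. It follows that
\[
\int b\cdot\nabla u^t=-t.
\]
In either case, distinct values of $t$ give distinct gradients.\qed

\section{Well-posed problems in Orlicz classes}\label{sec4}

In this section $\Omega$ is as in Theorem \ref{t2}, and \eqref{div} is assumed.

\subsection{Continuous dependence estimates}

Condition \eqref{div} is used only in the next lemma.

\begin{lemma}\label{weight}
For every small $\delta>0$ there exists a slow function $\varrho$ such that
\begin{equation}\label{rho}
\omega\le\varrho\le C_\delta\,\omega,\qquad
-t\varrho'(t)\le\frac\delta\gamma\,\omega(t)^\gamma\varrho(t)^{1-\gamma}.
\end{equation}
\end{lemma}
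\begin{proof}
By \eqref{om2}, there is $t_0\ge1$ such that $-t(\omega^\gamma)'\le\delta\omega^\gamma$ for
$t\ge t_0$. Set $y=1$ on $[0,t_0]$, and
\[
y(t)=\max\Big\{\omega(t)^\gamma,\ 1-\delta\int_{t_0}^t\omega(\tau)^\gamma\frac{d\tau}\tau\Big\}
\qquad\text{for }t>t_0.
\]
Then $\omega^\gamma\le y\le1$ and $0\le-ty'\le\delta\omega^\gamma$. By \eqref{div},
$y=\omega^\gamma$ for large $t$. The function $\varrho=y^{1/\gamma}$ satisfies \eqref{rho},
and it is slow if $\delta\le\gamma\ep_*$.
\end{proof}

\begin{lemma}\label{stab}
Let $u$ and $v$ be solutions with data $-\dv F$ and $-\dv\widetilde F$, where
$\D(F),\D(\widetilde F)<\infty$. Let $G=|\nabla u|+|\nabla v|$, and assume that
$S:=1+\int\Phi(G)<\infty$. Then, for every $\ep>0$,
\begin{equation}\label{st}
\int\Phi(|\nabla u-\nabla v|)\le\ep S+C_\ep\D(F-\widetilde F).
\end{equation}
\end{lemma}

\begin{proof}
Set $z=u-v$, $X=a(\nabla u)-a(\nabla v)$, $e=X\cdot\nabla z$, $H=F-\widetilde F$, and
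\[
g=M\nabla z+(1+G)^{1/2}.
\]
By \eqref{om}, $\omega(g)\le C\omega(G)$. Together with Lemma \ref{max}, this gives
\begin{equation}\label{S}
\int G^p\omega(g)+\int(1+G)^{p/2}+\int\Phi(g)\le CS.
\end{equation}
Let $\varrho$ be as in Lemma \ref{weight}. Below, $C$ is independent of $\delta$. The quantity
$J=\int e\,\varrho(g)$ is finite, since $e\le CG^p$ and $\varrho\le C_\delta\omega$.

Test the two equations with the function $z_\lambda$ of \eqref{trunc} and subtract. Since
$|\nabla z|\le M\nabla z\le g$,
\[
\int_{\{g\le\lambda\}}e\le\int_{\{g\le\lambda\}}|H|g+C\lambda\int_{\{g>\lambda\}}(|X|+|H|).
\]
Multiply by $-\varrho'(\lambda)$ and integrate over $\lambda>0$. The function
$\sigma=\omega^\gamma\varrho^{1-\gamma}$ is slow, so $\int_0^g\sigma\le2g\sigma(g)$. Also
$\sigma\le\varrho$ and $\varrho(\infty)=0$. Thus \eqref{rho} yields
\begin{equation}\label{J}
J\le C\delta\int|X|\,g\,\sigma(g)+C_\delta\int|H|\,g\,\omega(g).
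\end{equation}
We claim that
\begin{equation}\label{claim}
\int|X|\,g\,\sigma(g)\le C(J+S).
\end{equation}
If $p>2$, then $\frac12+\frac1p+\gamma=1$, and \eqref{e1} gives
\[
|X|g\sigma(g)\le C\big(e\varrho(g)\big)^{1/2}\big(g^p\varrho(g)\big)^{1/p}\big(G^p\omega(g)\big)^\gamma.
\]
By Lemma \ref{max}, \eqref{e1} and \eqref{S}, $\int g^p\varrho(g)\le C(J+S)$. So \eqref{claim}
follows from Young's inequality.

If $p<2$, then $\sigma=\varrho^{1/p'}\varsigma^{1/p}$, where
$\varsigma=\varrho^{p/2}\omega^{1-p/2}$ is slow and $\varsigma\le C_\delta\omega$. By
\eqref{e2}, Lemma \ref{max} and \eqref{S},
\[
\int|X|g\sigma(g)\le CJ+\int g^p\varsigma(g)\le C(J+S)+C\int|\nabla z|^p\varsigma(g).
\]
By \eqref{e2} again,
$|\nabla z|^p\varsigma(g)\le C(e\varrho(g))^{p/2}(G^p\omega(g))^{1-p/2}$. Hence \eqref{claim}
holds in this case too.

Next, for $0<\eta<1$,
\[
|H|g\,\omega(g)\le\eta\,\Phi(g)+C_\eta\Phi(|H|^{1/(p-1)}).
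\]
This is obvious where $|H|\le\eta g^{p-1}$, and elsewhere it follows from the monotonicity of
$t\omega(t)$. Insert this bound, with $\eta$ small depending on $\delta$, and \eqref{claim}
into \eqref{J}. For small $\delta$ we obtain
\[
\int e\,\omega(g)\le J\le C\delta S+C_\delta\D(H).
\]
Finally, \eqref{e1} and \eqref{e2} give $|\nabla z|^p\le\eta^2G^p+C_\eta e$ for any
$\eta\in(0,1)$. By \eqref{split} and \eqref{S},
\[
\int\Phi(|\nabla z|)\le C\eta S+C_\eta\int e\,\omega(g).
\]
Choosing first $\eta$ and then $\delta$ proves \eqref{st}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Uniqueness follows from \eqref{st} with $F=\widetilde F$, on letting $\ep\to0$. Taking $v=0$,
$\widetilde F=0$ and $\ep=\frac12$ gives
\begin{equation}\label{apr}
\int\Phi(|\nabla u|)\le1+C\D(F).
\end{equation}
Inequalities \eqref{st} and \eqref{apr} imply \eqref{cd}.

For existence, let $u_k$ be the weak solution for the field $F\one_{\{|F|\le k\}}$, normalized
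to have mean zero in the Neumann case. By \eqref{cd}, $\int\Phi(|\nabla u_k-\nabla u_l|)\to0$
as $k,l\to\infty$. Hence $u_k$ converges in $W^{1,r}(\Omega)$ for every $r\in[1,p)$. The limit
is a solution, and it satisfies \eqref{apr} by Fatou's lemma.\qed

\section{Data in Sobolev spaces of negative order}\label{sec5}

\subsection{A priori estimates for $p>n$}

Let $p>n$, so that $p>2$ and $\alpha=(p-n)/(p-1)$. Given a compact set $E\subset\Omega$, we
choose a bounded Lipschitz domain $O\supset E$ and a point $x_0\in O$ as follows. For the
Neumann problem, $\overline O\subset\Omega$, and functions in $\V^p$ are normalized to vanish
at $x_0$. For the Dirichlet problem, $O$ is a ball, $x_0\notin\Omega$, and functions in $\V^p$
are extended by $0$. In both cases these functions are continuous on $\overline O$ and vanish
at $x_0$.

\begin{lemma}\label{osc}
Let $z\in\V^p$ and $X\in L^{p'}(\Omega)$ satisfy $X\cdot\nabla z\ge c|\nabla z|^p$, with
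$c>0$. Assume that
\begin{equation}\label{dual}
\Big|\int X\cdot\nabla\phi\Big|\le N\big(\|\phi\|_{C^{0,\alpha}(O)}+\|\nabla\phi\|_{L^p(O)}\big)
\end{equation}
for all $\phi\in\V^p$ for which the right-hand side is finite. Then
$\|z\|_{L^\infty(\Omega)}\le CN^{1/(p-1)}$, where $C=C(p,c,O)$.
\end{lemma}

\begin{proof}
Dividing $X$ by $N$ and $z$ by $N^{1/(p-1)}$, we may assume that $N=1$. The set
$I=z(\overline O)$ is a compact interval containing $0$. Let $\Pi$ be the projection of $\R$
onto $I$. The test function $z-\Pi(z)$ vanishes in $O$, so its gradient vanishes by
\eqref{dual}. Thus $z(\Omega)\subset I$, and it suffices to bound $|I|$.

The image of the measure $|\nabla z|^pdx$ under $z$ is absolutely continuous, because
$\nabla z=0$ a.e.\ on the preimage of a null set. Let $m$ be its density. Define
\[
T(\tau)=\int_0^\tau\one_I\min\{1,m^{-1/(p-1)}\},\qquad\phi=T(z)\in\V^p.
\]
Since $(T')^{p-1}m\le1$, for $\tau_1<\tau_2$ we have
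\begin{equation}\label{flux}
\int_{\{\tau_1<z<\tau_2\}}|\nabla\phi|^p=\int_{\tau_1}^{\tau_2}(T')^pm\le T(\tau_2)-T(\tau_1).
\end{equation}
Given $x,y\in O$, apply Morrey's inequality in $O$ to the truncation of $\phi$ between the
values $\phi(x)$ and $\phi(y)$. By \eqref{flux},
\[
|\phi(x)-\phi(y)|\le C|x-y|^{1-n/p}|\phi(x)-\phi(y)|^{1/p}.
\]
Hence $|\phi(x)-\phi(y)|\le C|x-y|^\alpha$. It follows that
$\|\phi\|_{C^{0,\alpha}(O)}\le C$, that $\int_IT'\le C$, and, by \eqref{flux}, that
$\|\nabla\phi\|_{L^p}\le C$. Now \eqref{dual} gives
$c\int_IT'm\le\int X\cdot\nabla\phi\le C$. Since $p>2$, we have $T'(1+m)\ge1$ on $I$. Therefore
$|I|\le C$.
\end{proof}

Assume \eqref{bal}, and let $u,v$ be weak solutions with data $f,g\in W^{-s,q}\cap W^{-1,p'}$
supported in $E$. By Lemma \ref{GN} and \eqref{e1}, Lemma \ref{osc} applies to $z=u-v$ and
$X=a(\nabla u)-a(\nabla v)$. It gives
\begin{equation}\label{supw}
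\|u-v\|_{L^\infty(\Omega)}\le C\|f-g\|_{W^{-s,q}}^{1/(p-1)}.
\end{equation}

\begin{lemma}\label{grad}
Assume \eqref{bal} and $q<p'$, and set $r=q(p-1)$. Let $f,g$ be smooth, supported in $E$, and
bounded by $R$ in $W^{-s,q}$. There are $C,\nu>0$, independent of $f$ and $g$, such that the
weak solutions satisfy
\[
\|\nabla u\|_{L^r(\Omega)}\le C,\qquad
\|\nabla u-\nabla v\|_{L^r(\Omega)}\le C\|u-v\|_{L^\infty(\Omega)}^\nu.
\]
\end{lemma}

\begin{proof}
Note that $s<1$ and $p-1<r<p$. By \eqref{supw}, $|u|,|v|\le C$. Fix $k_0\ge0$ and a finite
union $\Gamma$ of dyadic cubes $Q$ of side $\ell_{k_0}=2^{-k_0}$, such that $E$ lies in the
interior of $\Gamma$ and $3Q\Subset\Omega$ for each $Q$. Let $\eta$ be smooth, with
$0\le\eta\le1$, $\eta=0$ near $E$ and $\eta=1$ outside $\Gamma$. The test functions $\eta^pu$,
$\eta^pv$ and $\eta^p(u-v)$ give
\begin{equation}\label{out}
\int_{\Omega\setminus\Gamma}|\nabla u|^p\le C,\qquad
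\int_{\Omega\setminus\Gamma}|\nabla u-\nabla v|^p\le C\|u-v\|_{L^\infty}.
\end{equation}

For a dyadic cube $Q\subset\Gamma$ of side $\ell_k$, $k\ge k_0$, let $u_Q\in u+W_0^{1,p}(3Q)$
solve $\dv a(\nabla u_Q)=0$ in $3Q$. Set
\[
[f]_Q=\sup\Big\{\int f\phi:\ \phi\in W^{1,p}_0(3Q),\ [\phi]_{s,q'}\le1\Big\},\qquad
\delta_Q=\big(\ell_k^{1-s-n/q}[f]_Q\big)^{\frac1{p-1}}.
\]
Lemmas \ref{GN} and \ref{osc}, applied to the Dirichlet problem in $3Q$ after rescaling, give
\begin{equation}\label{loc}
\|u-u_Q\|_{L^\infty(3Q)}\le C\ell_k\delta_Q.
\end{equation}
Below, sums run over the cubes of side $\ell_k$. The cubes $3Q$ have bounded overlap. Hence
$\|\sum\phi_Q\|_{W^{s,q'}}^{q'}\le C\sum[\phi_Q]_{s,q'}^{q'}$ whenever $\phi_Q$ is supported in
$3Q$. By duality $\sum[f]_Q^q\le C$, that is,
\begin{equation}\label{del}
\Big(\sum|Q|\delta_Q^r\Big)^{1/r}\le C\ell_k^\kappa,\qquad\kappa=\frac{1-s}{p-1}>0.
\end{equation}
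Since $r>p-1>np/(n+p)$, the Caccioppoli and Sobolev--Poincar\'e inequalities and \eqref{loc}
yield
\begin{equation}\label{Lam}
\Big(\frac1{|Q|}\int_{2Q}|\nabla u_Q|^p\Big)^{1/p}\le C\Lambda_Q,\qquad
\Lambda_Q:=\Big(\frac1{|Q|}\int_{3Q}|\nabla u|^r\Big)^{1/r}+\delta_Q.
\end{equation}
Moreover, $\sum|Q|\Lambda_Q^r\le C(1+\|\nabla u\|_{L^r})^r$.

If $h_1,h_2$ solve the homogeneous equation in $2Q$, testing with $h_1-h_2$ times a cut-off
function gives
\begin{equation}\label{two}
\int_Q|\nabla h_1-\nabla h_2|^p\le
\frac C{\ell_k}\|h_1-h_2\|_{L^\infty(2Q)}\int_{2Q}(|\nabla h_1|+|\nabla h_2|)^{p-1}.
\end{equation}
Let $Y_k=\sum\one_Q\nabla u_Q$. Apply \eqref{two} to $u_Q$ and $u_{\widehat Q}$, where
$\widehat Q$ is the dyadic parent of $Q$. By \eqref{loc}, \eqref{Lam}, H\"older's inequality
and \eqref{del},
\begin{equation}\label{tel}
\begin{aligned}
\|Y_k-Y_{k-1}\|_{L^r(\Gamma)}
&\le C\Big(\sum|Q|(\Lambda_Q+\Lambda_{\widehat Q})^{r/p'}(\delta_Q+\delta_{\widehat Q})^{r/p}\Big)^{1/r}\\
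&\le C(1+\|\nabla u\|_{L^r})^{1/p'}\ell_k^{\kappa/p}.
\end{aligned}
\end{equation}
Since $f$ is bounded, testing with $u-u_Q$ gives
$\int_{3Q}|\nabla u-\nabla u_Q|^p\le C|Q|(\ell_k\|f\|_{L^\infty})^{p'}$. Thus $Y_k\to\nabla u$
in $L^p(\Gamma)$. Also $\|Y_{k_0}\|_{L^r}\le C$, by Caccioppoli's inequality, \eqref{loc} and
the bound on $u$. Summing \eqref{tel} and using \eqref{out}, we get
$\|\nabla u\|_{L^r}\le C+C(1+\|\nabla u\|_{L^r})^{1/p'}$. This norm is finite, and so it is at
most $C$. In turn, $\|\nabla u-Y_k\|_{L^r(\Gamma)}\le C\ell_k^{\kappa/p}$.

The same holds for $v$. Apply \eqref{two} to $u_Q$ and $v_Q$, use \eqref{loc} for both, and
sum as in \eqref{tel}. Together with \eqref{out}, this gives
\[
\|\nabla u-\nabla v\|_{L^r(\Omega)}\le C\ell_k^{\kappa/p}+C\big(\|u-v\|_{L^\infty}/\ell_k\big)^{1/p}
\qquad\text{for all }k\ge k_0.
\]
Optimizing in $k$ proves the lemma with $\nu=\kappa/(p+p\kappa)$.
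\end{proof}

\subsection{Proofs of Theorems \ref{t3} and \ref{t4}}\label{s52}

\begin{proof}[Proof of Theorem \ref{t3}, part {\rm(i)}]
Let $u,v$ be approximable solutions with datum $f$, and let $f_k,g_k$ and $u_k,v_k$ be the
associated sequences. If $p>n$, then $\osc_\Omega(u_k-v_k)\to0$ by \eqref{supw}, and we are
done.

If $p\le n$, we adapt the usual argument for integrable data. Let $T_\tau$ denote truncation
at the levels $\pm\tau$, and let $I_k(\tau)=\int|\nabla T_\tau(u_k)|^p$. Testing with
$T_\tau(u_k)$ and using Lemma \ref{GN}, we find
\[
I_k(\tau)\le C\tau^{1-\vartheta}\big(\|T_\tau(u_k)\|_{L^p}+I_k(\tau)^{1/p}\big)^\vartheta.
\]
Hence $I_k(\tau)\le C\tau$ for $\tau\ge1$. As $k\to\infty$, $\|T_\tau(u_k)\|_{L^p}$ tends to
$\|T_\tau(u)\|_{L^p}$, which is $o(\tau)$ as $\tau\to\infty$. The same inequality then gives
$\limsup_kI_k(\tau)=o(\tau)$. The corresponding integrals $\widetilde I_k(\tau)$ for $v_k$
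behave likewise.

Let $\eta(y)=(1-|y|)_+$, $\sigma\ge1$ and $\tau\ge2\sigma$. The functions
$\phi_k=T_{2\sigma}(u_k-v_k)\,\eta(u_k/\tau)\,\eta(v_k/\tau)$ are bounded in
$W^{1,p}\cap L^\infty$, so $\langle f_k-g_k,\phi_k\rangle\to0$ by Lemma \ref{GN}. Testing with
them yields
\[
\limsup_k\int_{\{|u_k|,|v_k|<\sigma\}}[a(\nabla u_k)-a(\nabla v_k)]\cdot(\nabla u_k-\nabla v_k)
\le\frac{C\sigma}\tau\limsup_k\big(I_k(\tau)+\widetilde I_k(\tau)\big).
\]
Let $\tau\to\infty$. By \eqref{e1} and \eqref{e2}, the fields
$\eta(u_k/\sigma)\eta(v_k/\sigma)(\nabla T_\sigma(u_k)-\nabla T_\sigma(v_k))$ tend to $0$ in
$L^p$. They also converge weakly to $\eta(u/\sigma)\eta(v/\sigma)(\nabla u-\nabla v)$. Since
$\sigma$ is arbitrary, $\nabla u=\nabla v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}, part {\rm(ii)}]
We use the construction of Section \ref{sec3} with $\omega(t)$ comparable to
$(\log(2+t))^{-2/\gamma}$. It suffices to show that $f=-\dv F$ and the data $-\dv F_k$ of
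\eqref{Fk} belong to $W^{-s,q}$, and that $\dv F_k\to\dv F$ in this space, whenever
\[
\nu:=s-\alpha-(1-\alpha)p/q'>0.
\]
This condition implies that $q<p'$ and $(1-s)q<1$. We write $\lessapprox$ for inequalities that
hold up to a constant times a fixed power of the index. By Section \ref{s31},
$G_k\lessapprox2^{(1-\alpha)k}$ and $V_k\lessapprox2^{-(1-\alpha)pk}$. Hence
\begin{equation}\label{size}
G_k^{p-1}V_k^{1/q}\ell_k^{s-1}\lessapprox2^{-\nu k}.
\end{equation}

Suppose that a field $P$ satisfies $|P|\le CG_k^{p-1}$, vanishes outside a set of measure
$CV_k$, and has total variation at most $CG_k^{p-1}V_k/\ell_k$. Then
\[
\|P(\cdot+y)-P\|_{L^q}^q\le CG_k^{(p-1)q}V_k\min\{1,|y|/\ell_k\}.
\]
If $s<1$, integrate this against $|y|^{-n-(1-s)q}dy$. If $s=1$, only $\|P\|_{L^q}$ is needed.
In both cases \eqref{neg} and \eqref{size} give
\begin{equation}\label{piece}
\|\dv P\|_{W^{-s,q}}\lessapprox2^{-\nu k}.
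\end{equation}

Since $a$ does not depend on $x$, the field $P_k=a(\nabla w)\one_{U_k}$ is constant on each of
$2n$ pyramids that partition a Whitney cube. So \eqref{piece} applies to $P_k$. As
$F=\sum_jP_j$, we conclude that $f\in W^{-s,q}$ and that $-\dv a(\nabla w_k)\to f$ in
$W^{-s,q}$. It remains to consider the divergence of $R_k=F_k-a(\nabla w_k)$.

If $p>2$, then $\dv R_k=-t\dv(\chi_kb)=-t\,b\cdot\nabla\chi_k$. By the second inequality in
\eqref{neg}, and since $\beta_j\le G_j^{p-1}$ and $q<p'$,
\[
\|\dv R_k\|_{W^{-s,q}}\le C\ell_k^{s-1}\|b\|_{L^q(\{d\le2\ell_k\})}
\le C\ell_k^{s-1}\Big(\sum_{j\ge k}V_jG_j^{(p-1)q}\Big)^{1/q}\lessapprox2^{-\nu k}.
\]

If $p<2$, then $p<n$. So $\nabla\psi_k$ equals a constant vector $c_k$ in $N_k$, with
$|c_k|\le CG_k$. In $N_k$ we also have $\nabla w_k=\one_{U_{k+4}}\nabla w$. Thus
\[
R_k=\one_{N_k}\big[a(\one_{U_{k+4}}\nabla w+tc_k)-a(\one_{U_{k+4}}\nabla w)\big].
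\]
The set $N_k$ is a product of finite unions of intervals of length at least $\ell_k/2$, so its
perimeter is at most $CV_k/\ell_k$. The bracket is bounded by $CG_k^{p-1}$ and has total
variation at most $CG_k^{p-1}V_k/\ell_k$. Hence \eqref{piece} applies to $R_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $f_k$ be mollifications of $f$. They converge to $f$ in $W^{-s,q}$ and, for large $k$, are
supported in a fixed compact neighbourhood of $E$ in $\Omega$. By \eqref{supw} and Lemma
\ref{grad}, the weak solutions $u_k$ converge uniformly, and their gradients converge in
$L^{q(p-1)}(\Omega)$. Thus $a(\nabla u_k)$ converges in $L^q(\Omega)$, and the limit $u$ is an
approximable solution. It is unique by Theorem \ref{t3}(i). Estimate \eqref{supw} and the
estimates of Lemma \ref{grad} pass to the limit, and give the remaining assertions.
\end{proof}

\section{Applications and examples}\label{sec6}

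In Examples 1--3, $\Omega$ is a bounded Lipschitz domain.

\medskip\noindent
{\bf Example 1} (Lebesgue spaces). Apply Theorem \ref{t1} with
$\omega(t)=(\log(2+t))^{-2/\gamma}$. It shows that the operator
$u\mapsto\dv(|\nabla u|^{p-2}\nabla u)$ is not injective on $W^{1,r}_0(\Omega)$ for any
$r\in(\max\{1,p-1\},p)$. Its inverse, defined on $W^{-1,p'}(\Omega)$, has no continuous
extension to $W^{-1,r/(p-1)}(\Omega)$, even with respect to convergence in measure of the
solutions.

\medskip\noindent
{\bf Example 2} (Zygmund spaces). Let $\omega(t)$ behave like
$(\log t)^{-\theta}(\log\log t)^{-\kappa}$ near infinity, with $\theta>0$ and $\kappa\in\R$.
By Theorems \ref{t1} and \ref{t2}, uniqueness holds if and only if either
$\theta<\frac{2p}{|p-2|}$, or $\theta=\frac{2p}{|p-2|}$ and $\kappa\le\frac{2p}{|p-2|}$.

\medskip\noindent
{\bf Example 3} (Grand Lebesgue spaces). Given $\theta>0$, consider the class of solutions
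with
\[
\sup_{0<\ep<p-1}\ep^\theta\int|\nabla u|^{p-\ep}<\infty,
\]
as in \cite{GIS}. It contains the class of Example 2 with $\kappa=0$. The choice
$\ep=1/\log\tau$ gives $\int_{\{|\nabla u|\le\tau\}}|\nabla u|^p\le C(\log\tau)^\theta$ for
large $\tau$. Taking $\tau=\exp(2^j)$ and summing shows that the class is contained in that of
Example 2 with $\kappa=2$. Since $2<\frac{2p}{|p-2|}$, uniqueness holds if and only if
$\theta\le\frac{2p}{|p-2|}$.

\medskip\noindent
{\bf Example 4} (Data close to $L^1$). Let $p\le n$, and let $f$ be the datum of Theorem
\ref{t3}(ii). For every $s\in(0,1]$, it belongs to $W^{-s,q}$ if $q$ is close to $1$. Outside
the null set $K$ it is a locally finite measure, and the mass of $\dv P_j$ is at most
$CG_j^{p-1}V_j/\ell_j\lessapprox1$. So the mass of $f$ in $\{d>\rho\}$ grows at most like a
power of $\log(1/\rho)$. Thus the uniqueness of approximable solutions with $L^1$ data, proved
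in \cite{ACMM}, does not survive an arbitrarily small loss of smoothness of the datum, even in
a ball.

\medskip\noindent
{\bf Example 5} (Measures in a weak distance). Let $p>n$, and let $u,v$ be the weak solutions
whose data are finite measures $\mu,\widetilde\mu$ supported in a compact set
$E\subset\Omega$. Lemma \ref{osc} gives
\[
\osc_\Omega(u-v)^{p-1}\le C\sup\Big\{\int\phi\,d(\mu-\widetilde\mu):\
\|\phi\|_{C^{0,\alpha}(\rn)}\le1\Big\},\qquad\alpha=\frac{p-n}{p-1},
\]
with $C$ independent of the masses. For the $p$-Laplacian, $\alpha$ cannot be replaced by any
$\beta\in(\alpha,1]$. Indeed, take $\alpha<s<\beta$ and $q$ so close to $1$ that \eqref{bal}
fails. The data $-\dv F_k$ in \eqref{Fk} are then finite measures. Those corresponding to
$t=1$ and $t=0$ have a difference that tends to $0$ in $W^{-s,q}$, and hence in the dual of
$C^{0,\beta}$. Along a subsequence, however, the difference of the solutions tends to the
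non-constant function $u^1-u^0$.

\begin{thebibliography}{99}\small

\bibitem{AF} E.~Acerbi and N.~Fusco, Semicontinuity problems in the calculus of variations,
\emph{Arch. Rational Mech. Anal.} {\bf86} (1984), 125--145.

\bibitem{ACMM} A.~Alvino, A.~Cianchi, V.~G.~Maz'ya and A.~Mercaldo, Well-posed elliptic
Neumann problems involving irregular data and domains, \emph{Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire} {\bf27} (2010), 1017--1054; arXiv:0906.1470.

\bibitem{BDS} A.~Kh.~Balci, L.~Diening and M.~Surnachev, New examples on Lavrentiev gap using
fractals, \emph{Calc. Var. Partial Differential Equations} {\bf59} (2020), no.~180.

\bibitem{BaS} A.~Kh.~Balci and M.~Surnachev, Lavrentiev gap for some classes of generalized
Orlicz functions, \emph{Nonlinear Anal.} {\bf207} (2021), 112329.

\bibitem{BBGGPV} P.~B\'enilan, L.~Boccardo, T.~Gallou\"et, R.~Gariepy, M.~Pierre and
J.~L.~V\'azquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear
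elliptic equations, \emph{Ann. Scuola Norm. Sup. Pisa} {\bf22} (1995), 241--273.

\bibitem{BjS} J.~Bj\"orn and N.~Shanmugalingam, Poincar\'e inequalities, uniform domains and
extension properties for Newton--Sobolev functions in metric spaces, \emph{J. Math. Anal.
Appl.} {\bf332} (2007), 190--208.

\bibitem{BGO} L.~Boccardo, T.~Gallou\"et and L.~Orsina, Existence and uniqueness of entropy
solutions for nonlinear elliptic equations with measure data, \emph{Ann. Inst. H. Poincar\'e
Anal. Non Lin\'eaire} {\bf13} (1996), 539--551.

\bibitem{BuS} M.~Bul\'{\i}\v{c}ek and S.~Schwarzacher, Existence of very weak solutions to
elliptic systems of $p$-Laplacian type, \emph{Calc. Var. Partial Differential Equations}
{\bf55} (2016), no.~52.

\bibitem{CT} M.~Colombo and R.~Tione, Non-classical solutions of the $p$-Laplace equation,
arXiv:2201.07484.

\bibitem{DallA} A.~Dall'Aglio, Approximated solutions of equations with $L^1$ data.
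Application to the $H$-convergence of quasi-linear parabolic equations, \emph{Ann. Mat. Pura
Appl.} {\bf170} (1996), 207--240.

\bibitem{DE} L.~Diening and F.~Ettwein, Fractional estimates for non-differentiable elliptic
systems with general growth, \emph{Forum Math.} {\bf20} (2008), 523--556.

\bibitem{DMS} L.~Diening, J.~M\'alek and M.~Steinhauer, On Lipschitz truncations of Sobolev
functions (with variable exponent) and their selected applications, \emph{ESAIM Control Optim.
Calc. Var.} {\bf14} (2008), 211--232.

\bibitem{FGM} F.~Farroni, L.~Greco and G.~Moscariello, Stability for $p$-Laplace type equation
in a borderline case, \emph{Nonlinear Anal.} {\bf116} (2015), 100--111.

\bibitem{GIS} L.~Greco, T.~Iwaniec and C.~Sbordone, Inverting the $p$-harmonic operator,
\emph{Manuscripta Math.} {\bf92} (1997), 249--258.

\bibitem{HK} P.~Haj\l asz and P.~Koskela, Sobolev met Poincar\'e, \emph{Mem. Amer. Math. Soc.}
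{\bf145} (2000), no.~688.

\bibitem{IS} T.~Iwaniec and C.~Sbordone, Weak minima of variational integrals, \emph{J. Reine
Angew. Math.} {\bf454} (1994), 143--161.

\bibitem{Le} J.~L.~Lewis, On very weak solutions of certain elliptic systems, \emph{Comm.
Partial Differential Equations} {\bf18} (1993), 1515--1537.

\bibitem{Ma} V.~G.~Maz'ya, \emph{Sobolev Spaces}, Springer, Berlin, 1985.

\bibitem{Me} N.~G.~Meyers, An $L^p$-estimate for the gradient of solutions of second order
elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} {\bf17} (1963), 189--206.

\bibitem{Se} J.~Serrin, Pathological solutions of elliptic differential equations, \emph{Ann.
Scuola Norm. Sup. Pisa} {\bf18} (1964), 385--387.

\bibitem{Tr} H.~Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, Basel, 1983.

\bibitem{Zh} V.~V.~Zhikov, On Lavrentiev's phenomenon, \emph{Russian J. Math. Phys.} {\bf3}
(1995), 249--269.

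\end{thebibliography}
\end{document}
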